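\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Expect}{\operatorname{\mathbb{E}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\abs}[1]{\vert #1 \vert}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\psdle}{\preccurlyeq}
\newcommand{\psdge}{\succcurlyeq}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{Electrical Flows in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Effective resistance, graph Laplacian, matrix concentration, random matrix, randomized algorithm}

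\begin{abstract}
Fast solvers for graph Laplacian systems replace a network by a random sample of its edges, and they typically certify the sample with a tool such as the matrix Freedman inequality. The dimensional factor in this inequality cannot be removed, and it stands in the way of a linear running time. This paper shows that a weaker, dimension-free kind of control is enough. The result is a randomized algorithm that computes the electrical flow in any weighted network with $m$ edges, to relative error $\eps$, with $O(m\log(1/\eps))$ expected operations. The best previous bound, due to Jambulapati and Sidford, is larger by a power of $\log\log m$. It follows that a Laplacian system with polynomially bounded weights can be solved with $O(m\log(1/\eps)+m\log\log m)$ expected operations.
\end{abstract}

\maketitle

\section{An Introduction to Fast Laplacian Solvers}

One of the best known applications of the matrix Freedman inequality~\cite{Oli10,Tro11} is the analysis of randomized Gaussian elimination for graph Laplacians~\cite{KS16}; see the survey~\cite{Tro26}. This algorithm belongs to a long line of solvers whose cost is \emph{nearly} linear in the number of edges. The question behind all of this work is whether the cost can be exactly linear.

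This paper gives a positive answer for the problem of computing the electrical flow. We first fix notation and review the earlier results. Then we state the main theorems and describe the ideas in the proof.

\subsection{Networks}

A \emph{network} $G$ is a connected multigraph with vertex set $V$, edge set $E$, and a positive weight $w_e$ on each edge. Loops are allowed. We write $m=\abs{E}$, and we call $n=\abs{V}-1$ the \emph{rank}. Orient the edges arbitrarily, and let $b_e\in\R^V$ be the indicator of the head of $e$ minus the indicator of its tail.

A \emph{potential} is a vector $x\in\R^V$. A \emph{demand} is a vector $g\in\R^V$ whose entries sum to zero. A \emph{field} is a vector $y\in\R^E$. We regard $y_e$ as a voltage drop, so that $w_ey_e$ is the current. Fields carry the inner product $\langle y,z\rangle=\sum_e w_ey_ez_e$ and the associated norm $\norm{\cdot}$. Define
$$
(\nabla x)_e=\nabla_e x:=b_e^*x,\qquad
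\dv y:=\sum\nolimits_e w_ey_eb_e,\qquad
L:=\dv\nabla=\sum\nolimits_e w_eb_eb_e^*.
$$
The matrix $L$ is the \emph{Laplacian}, and $L^\dagger$ is its pseudoinverse. A \emph{circulation} is a field with zero divergence. The circulations form the orthogonal complement of the gradients. The \emph{electrical flow} for the demand $g$ is the field $\nabla L^\dagger g$, which has the least norm among all fields with divergence $g$.

For an edge set $H$, the symbols $\norm{y}_H$ and $L_H$ mean that the defining sums are restricted to $H$. For a positive-semidefinite matrix $M$, we write $\norm{x}_M^2=x^*Mx$.

\subsection{Freedman's Inequality and Laplacian Solvers}

Here is the form of the matrix Freedman inequality~\cite[Thm.~1.2]{Tro11} that is used to analyze edge sampling.

\begin{thm}[Matrix Freedman]\label{thm:freedman}
Let $X_1,\dots,X_N$ be a martingale difference sequence of self-adjoint $d\times d$ matrices. Suppose that $\lambda_{\max}(X_i)\le R$ and $\norm{\sum_i\Expect_{i-1}X_i^2}\le\sigma^2$ almost surely. Then
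$$
\mathbb{P}\Big\{\lambda_{\max}\Big(\sum\nolimits_iX_i\Big)\ge t\Big\}
\le d\cdot\exp\Big(\frac{-t^2/2}{\sigma^2+Rt/3}\Big)\quad\text{for $t\ge0$.}
$$
\end{thm}

Because of the factor $d$, this result certifies a sample only when it has on the order of $n\log n$ edges. The loss is real. An independent sample of $O(n)$ edges from a complete graph has isolated vertices with high probability.

Spielman and Teng~\cite{ST14} found the first solver with cost $m(\log n)^{O(1)}\log(1/\eps)$. Up to powers of $\log\log n$, the overhead was reduced to $\log n$ by Koutis, Miller, and Peng~\cite{KMP11}, and then to $\sqrt{\log n}$ by Cohen et al.~\cite{CKM14}, who asked only that a preconditioner be good in expectation. Kelner et al.~\cite{KOSZ13} gave a simple algorithm that works directly with flows. The martingale method of Kyng and Sachdeva~\cite{KS16} has overhead $\log^3n$. To the best of our knowledge, the record belongs to Jambulapati and Sidford~\cite{JS21}, whose solver has expected cost
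$$
O\big(m\,(\log\log n)^{O(1)}\log(1/\eps)\big).
$$

\subsection{Main Results}

We count operations in the usual model of real arithmetic. An arithmetic operation, a square root, a comparison, a memory access, and a draw from the uniform or standard normal distribution each have unit cost.

\begin{thm}[Electrical Flows in Linear Time]\label{thm:main}
There is a randomized algorithm with the following properties. The input is a network with $m$ edges, a demand $g$, and a tolerance $\eps\in(0,1/2]$. The output is a field $z$ that satisfies $\dv z=g$ exactly. With probability at least $1-\eps$,
$$
\norm{z-\nabla L^\dagger g}\le\eps\,\norm{\nabla L^\dagger g}.
$$
The expected number of operations is $O(m\log(1/\eps))$. The implied constant is absolute, and there is no restriction on the weights.
\end{thm}

Thus, a bounded amount of work per edge yields the voltage drops on all the edges to any fixed relative accuracy in the energy norm. It also yields an effective resistance, because $\norm{z}^2$ is within a factor $1+\eps^2$ of $g^*L^\dagger g$. For fixed $\eps$, the cost has the same order as the size of the input.

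The field $z$ is close to a gradient, but it need not be one. To obtain the vertex potentials, we pay an additive term.

\begin{thm}[Laplacian Systems]\label{thm:potentials}
There is a randomized algorithm that takes the same input and returns a potential $x$ with
$$
\norm{x-L^\dagger g}_L\le\eps\,\norm{L^\dagger g}_L
$$
with probability at least $3/4$. The expected cost is $O(m\log(1/\eps)+m\log m)$ for arbitrary weights. When the ratios of the weights are bounded by a fixed power of $m$, the expected cost is
$$
O\big(m\log(1/\eps)+m\log\log m\big).
$$
\end{thm}

The last bound equals $O(m\log(1/\eps))$ as soon as $\eps\le1/\log m$. We do not know how to remove the term $m\log\log m$ when potentials are required at lower accuracy. We also stress that the constants in our argument are enormous, and that we do not study bit complexity.

\subsection{Tools and Techniques}

The algorithm alternates between two reductions. One removes edges from a dense network, and the other removes vertices from a sparse network. All sampling rates are constants. This plan is modeled on the linear-time spanning tree algorithm of Karger, Klein, and Tarjan~\cite{KKT95}.

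The difficulty is the edge reduction. At a constant sampling rate, some directions are badly underrepresented in the sample, and the error of a recursive call may point in exactly these directions. We use three devices to survive this.

First, the recursion returns flows. A flow on a sample is also a flow on the whole network, so its error cannot be amplified by the edges that were left out.

Second, we still need potentials to estimate the voltage drops on the missing edges. Although their energy may be huge, a dimension-free inequality (Proposition~\ref{prop:domination}) controls the \emph{first} moment of the error on each edge. The edgewise median of three independent estimates then has a small \emph{second} moment.

Third, we must find the important edges by means of a solver that can fail. We arrange for the error of the solver to be independent of the Gaussian signal that we feed it. Such an error cannot conceal an important edge.

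Several ingredients come from earlier work. Gaussian estimates of effective resistances follow the sketching idea of~\cite{SS11}. Estimation from a uniform sample appears in~\cite{KLP12,CLM15}. The combination of symmetrization and contraction in Proposition~\ref{prop:domination} is the one used for $\ell_1$ embeddings~\cite{Tal90,CP15}. The random-walk estimator of a Schur complement is due to Durfee et al.~\cite{DGGP19}. Preconditioning by a maximum spanning tree goes back to Vaidya.

\section{Sampling without a Dimensional Factor}

This section contains the probability estimates. The first one replaces the lower bound on a sampled quadratic form that Theorem~\ref{thm:freedman} would provide. It is uniform over all vectors, but it measures them in a fixed weighted $\ell_1$ norm.

\begin{prop}[Domination]\label{prop:domination}
Let $M$ be a positive-definite matrix, let $v_1,\dots,v_m$ be vectors, and put $\tau_e=v_e^*M^{-1}v_e$. Let $\delta_1,\dots,\delta_m$ be independent Bernoulli variables with mean $p$. Define the random set
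$$
\mathcal{X}=\Big\{x:\ x^*Mx\le1\ \text{ and }\ \sum\nolimits_e\delta_e(v_e^*x)^2\le1\Big\}.
$$
For all fixed numbers $a_e\ge0$,
$$
\Expect\sup_{x\in\mathcal{X}}\sum\nolimits_e a_e\abs{v_e^*x}
\le\frac{3}{\sqrt p}\Big(\sum\nolimits_e a_e^2(1+\tau_e)\Big)^{1/2}.
$$
\end{prop}

\begin{proof}
Split each summand using $1=\delta_e/p+(1-\delta_e/p)$. For $x\in\mathcal{X}$, the first part of the sum is at most $p^{-1}(\sum_e\delta_ea_e^2)^{1/2}$ by Cauchy--Schwarz. Its expectation is at most $p^{-1/2}(\sum_ea_e^2)^{1/2}$.

For the second part, enlarge $\mathcal{X}$ to the fixed ellipsoid $x^*Mx\le1$, and let $\{\eps_e\}$ be independent random signs. The contraction principle~\cite[proof of Thm.~4.12]{LT91} states that $\Expect\sup_t\sum_e\eps_e\abs{t_e}\le\Expect\sup_t\sum_e\eps_et_e$ when $t$ ranges over a bounded set. Symmetrization, followed by contraction, gives
\begin{align*}
\Expect\sup_x\sum\nolimits_e(1-\delta_e/p)\,a_e\abs{v_e^*x}
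&\le\frac2p\Expect\sup_x\sum\nolimits_e\eps_e\delta_ea_e\abs{v_e^*x}\\
&\le\frac2p\Expect\Big\Vert\sum\nolimits_e\eps_e\delta_ea_ev_e\Big\Vert_{M^{-1}}
\le\frac{2}{\sqrt p}\Big(\sum\nolimits_ea_e^2\tau_e\Big)^{1/2}.
\end{align*}
Add the two bounds.
\end{proof}

Suppose that an edge set $H$ connects all the vertices of a network. For every edge $e$, in $H$ or not, define the \emph{leverage} $\tau_e(H):=w_e\,b_e^*L_H^\dagger b_e$. After a uniform sample is added to $H$, few edges have large leverage. This fact is a form of~\cite[Thm.~1]{CLM15}, and we include the short proof.

\begin{lemma}\label{lem:count}
Let $S$ contain each edge independently with probability $p$. Then
$$
\Expect\sum\nolimits_e\min\{1,\tau_e(H\cup S)\}\le2n/p.
$$
\end{lemma}

\begin{proof}
Put $\ell_e=\tau_e(H\cup S\cup\{e\})$ and $\tau=\tau_e(H\cup S)$. By the Sherman--Morrison formula, $\ell_e$ equals either $\tau$ or $\tau/(1+\tau)$, so $\min\{1,\tau\}\le2\ell_e$. The variable $\ell_e$ is independent of the event $e\in S$. Therefore, $p\sum_e\Expect\ell_e=\Expect\sum_{e\in S}\tau_e(H\cup S)\le n$, because the leverages of the edges of $H\cup S$ sum to $n$.
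\end{proof}

Finally, we convert first moments into second moments.

\begin{lemma}[Median]\label{lem:median}
Fix a field $z$. Suppose that a random field $u$ and an event $\cE$ satisfy
$$
\Expect\Big[\ind_{\cE}\sum\nolimits_ea_e\sqrt{w_e}\,\abs{u_e-z_e}\Big]\le\rho\,\Big(\sum\nolimits_ea_e^2\Big)^{1/2}
\quad\text{for all fixed $a_e\ge0$.}
$$
Take three independent copies $(u^i,\cE^i)$, and let $\hat u$ be the edgewise median of the $u^i$. Then
$$
\Expect\big[\ind_{\cE^1\cap\cE^2\cap\cE^3}\norm{\hat u-z}^2\big]\le3\rho^2.
$$
\end{lemma}

\begin{proof}
By duality, $\sum_ew_e(\Expect\ind_\cE\abs{u_e-z_e})^2\le\rho^2$. On each edge, two of the three errors are at least as large in magnitude as the error of the median. Thus $\abs{\hat u_e-z_e}^2\le\sum_{i<j}\abs{u_e^i-z_e}\abs{u_e^j-z_e}$. Take expectations using independence.
\end{proof}

\section{Proof of the Main Theorem}

The recursion requires a slightly more general problem. An \emph{instance} $(G,y,g)$ consists of a network, a field, and a demand. A field $z$ is \emph{feasible} when $\dv z=g$. The \emph{target} $z_\star$ is the unique feasible field for which $z_\star-y$ is a gradient.

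When $y=0$, the target is the electrical flow. When $g=0$, the target is the orthogonal projection of $y$ onto the circulations. For any field $u$, the instance $(G,y-u,g-\dv u)$ has target $z_\star-u$.

A \emph{step} for $G$ is a randomized procedure that accepts any instance on $G$, always returns a feasible field $z$, and achieves $\norm{z-z_\star}\le\frac12\norm{z_\star}$ with probability at least $1/2$.

\begin{thm}\label{thm:step}
There is an algorithm that performs a step for any network with $O(m)$ expected operations.
\end{thm}

Theorem~\ref{thm:main} follows when we apply the next lemma with $y=0$.

\begin{lemma}[Amplification]\label{lem:amplify}
Let $\eps\in(0,1/2]$. Using $O(\log(1/\eps))$ steps, and $O(m)$ additional operations per step, we can compute a feasible field $z$ such that $\norm{z-z_\star}\le\eps\norm{z_\star}$ with probability at least $1-\eps$.
\end{lemma}

\begin{proof}
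For feasible $z$, orthogonality gives $\norm{z-y}^2=\norm{z-z_\star}^2+\norm{z_\star-y}^2$. So we can tell which of two feasible fields is closer to the target. Perform $N$ steps on the given instance, and keep the best output $z$. Its error is at most $\norm{z_\star}$, except with probability $2^{-N}$.

Next, repeat the following $N$ times. Perform a step on $(G,y-z,0)$, and add the output to $z$ if this reduces the error. Each repetition multiplies the expected squared error by at most $5/8$. By Markov's inequality, the total failure probability is at most $2^{-N}+\eps^{-2}(5/8)^N$.
\end{proof}

We refer to this procedure as a \emph{call with accuracy $\eps$}, and we say that it \emph{succeeds} when the error bound holds.

\subsection{Two Reductions}

In the sequel, $C$ denotes an absolute constant whose value may change. It never depends on the parameters $K$ and $k$ below.

\begin{prop}[Edge Reduction]\label{prop:edges}
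Let $K$ be a sufficiently large integer, and suppose that $n\ge1$ and $m\ge K^5n$. A step for $G$ can be performed with $O_K(m)$ expected operations together with the following recursive work. For each $j\ge0$, there are at most $C(j+\log K)$ steps on networks with rank at most $n$ and with at most $C2^{-j/2}m/K$ edges.
\end{prop}

\begin{prop}[Vertex Reduction]\label{prop:vertices}
Let $k$ be a sufficiently large integer. A step for $G$ can be performed with $O_k(m)$ expected operations together with at most $C\log k$ steps on networks with rank at most $2m/k$ and with at most $2k^{20}m$ edges.
\end{prop}

We establish these results in Sections~\ref{sec:edges} and~\ref{sec:vertices}. The second reduction creates a great many edges, but the first removes them so cheaply that the trade is profitable.

\begin{proof}[Proof of Theorem~\ref{thm:step} from Propositions~\ref{prop:edges} and~\ref{prop:vertices}]
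Put $\theta=1/42$, and define
$$
\Psi(m,n):=m+k^{21}m^\theta n^{1-\theta}.
$$
This function increases in both arguments, and $\Psi(\lambda m,n)\le\lambda^\theta\Psi(m,n)$ for $0\le\lambda\le1$.

If $n=0$, every edge is a loop and the target is $y$. If $n\ge1$ and $m\ge K^5n$, use the edge reduction. The sum of $\Psi$ over the recursive steps is at most
$$
\sum\nolimits_{j\ge0}C(j+\log K)\big(C2^{-j/2}/K\big)^\theta\cdot\Psi(m,n).
$$
Fix $K$ so large that this is at most $\frac12\Psi(m,n)$.

If $m<K^5n$, use the vertex reduction. In this case $\Psi(m,n)\ge k^{21}K^{-5}m$, while
$$
\Psi(2k^{20}m,\,2m/k)=2k^{20}m+2k^{21}k^{-1/2}m\le4K^5k^{-1/2}\,\Psi(m,n).
$$
Fix $k$ so large that the sum of $\Psi$ over the $C\log k$ recursive steps is again at most $\frac12\Psi(m,n)$.

Now $K$ and $k$ are absolute constants, so the expected nonrecursive work is at most $Am\le A\Psi(m,n)$ for an absolute constant $A$. By induction on $\lceil\log_2\Psi\rceil$, the expected total cost is at most $2A\Psi(m,n)$. This is $O(m)$ because $n\le m$.
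\end{proof}

\subsection{Contracting a Forest}

Both reductions use the same combinatorial construction. Recall that a maximum-weight spanning tree can be computed in linear expected time by comparing weights~\cite{KKT95}. We break ties by a fixed rule. The \emph{degree} of a vertex is the number of incident edges, with loops counted twice.

\begin{lemma}[Forest]\label{lem:forest}
Suppose that we know the degrees of $G$ and a maximum spanning tree $\cT$. Let $k\ge1$. With $O(\abs V)$ expected operations, we can find a nonempty set $T$ of at most $1+2m/k$ \emph{terminals} and a forest $F\subset\cT$ with three properties.
\begin{enumerate}
\item When the terminals are merged into one vertex, $F$ becomes a maximum spanning tree. In particular, each tree of $F$ contains exactly one terminal.
\item Each component of $F-T$ has total degree at most $k$ in $G$.
\item Every potential $\chi$ that vanishes on $T$ satisfies
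\begin{equation}\label{eq:poincare}
\norm{\nabla\chi}\le2k\,\norm{\nabla\chi}_F.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Root $\cT$, and proceed upward from the leaves. The load of a vertex is its degree plus the loads of its nonterminal children. A vertex becomes a terminal if it is the root or if its load exceeds $k$. The loads of distinct terminals count disjoint sets of vertices, which gives the bound on $\abs T$. Each component of $\cT-T$ has total degree at most $k$.

Merge the terminals, and let $F$ be a maximum spanning tree of the image of $\cT$. For every threshold, the edges of $\cT$ above the threshold connect the same vertices as the edges of $G$ above the threshold. This remains true after merging. Hence (1) holds, and (2) is immediate.

For an edge $e$, consider the path in $F$ that joins its endpoints after merging. This path has at most $2k$ edges, and each has weight at least $w_e$. Therefore, $w_e(\nabla_e\chi)^2$ is at most $2k$ times the sum of $w_f(\nabla_f\chi)^2$ along the path. An edge $f\in F$ lies on this path only if $e$ has an endpoint in the subtree below $f$. By (2), there are at most $k$ such edges $e$. Sum over $e$ to reach~\eqref{eq:poincare}.
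\end{proof}

Let $G/F$ be the network obtained by contracting each tree of $F$ to its terminal. We retain all edges, some as loops, so $G$ and $G/F$ have the same fields. The rank of $G/F$ is at most $2m/k$, and $\cT\setminus F$ is a maximum spanning tree for it. We identify a potential on $G/F$ with the potential on $G$ that is constant on each tree.

We will often \emph{integrate a field $y$ along $F$}. This means computing, in linear time, the potential $x$ that vanishes on $T$ and has $\nabla x=y$ on $F$.

\section{Removing Edges}\label{sec:edges}

This section demonstrates Proposition~\ref{prop:edges}. We first describe and analyze a procedure that places no limit on the sizes of the networks in its recursive calls. For this purpose, one may imagine that an oversized instance is solved exactly. The limits are imposed at the end.

\subsection{Chains}

Put $G_0=G$, and let $\cT_0$ be a maximum spanning tree. Apply Lemma~\ref{lem:forest} to $G_j$ with parameter $k_j=2K^54^{j+1}$ to obtain a forest $F_j$. Set $G_{j+1}=G_j/F_j$ and $\cT_{j+1}=\cT_j\setminus F_j$. The rank of $G_j$ satisfies
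\begin{equation}\label{eq:ranks}
n_j\le K^{-5}4^{-j}m.
\end{equation}
Stop at the first index $J$ with $n_J=0$. We record only the trees, the degrees, and the contraction maps, so the total cost is $O(m)$. This hierarchy is not random.

A \emph{chain} $\cB$ is a sequence of edge sets $B_0\supset B_1\supset\dots\supset B_{J-1}$ with $B_j\supset\cT_j$. We regard $B_j$ as a network on the vertices of $G_j$. For each $e\in E$, define
$$
\tau_e(\cB):=\sum\nolimits_j\tau_e(B_j),
$$
where the $j$th leverage is computed in $G_j$. A potential $\psi$ is \emph{$\rho$-small for $\cB$} if, up to an additive constant, $\psi=\sum_j\psi_j$, where $\psi_j$ is a potential on $G_j$ with $\norm{\nabla\psi_j}_{B_j}\le4^{-j}\rho$.

To \emph{sprinkle} a chain, let $S_0$ contain each edge independently with probability $1/K$, and let $S_{j+1}$ retain each edge of $S_j$ independently with probability $1/2$. The new chain $\cB^+$ has levels $B_j^+=B_j\cup S_j$.

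\begin{lemma}[Sprinkling]\label{lem:sprinkle}
Fix a chain $\cB$ and numbers $a_e\ge0$. Then
\begin{gather}
\Expect\sum\nolimits_e\min\{1,\tau_e(\cB^+)\}\le4K^{-4}m,\label{eq:few}\\
\Expect\sup_\psi\sum\nolimits_ea_e\sqrt{w_e}\,\abs{\nabla_e\psi}
\le5\rho\sqrt K\,\Big(\sum\nolimits_ea_e^2\big(1+\tau_e(\cB)\big)\Big)^{1/2},\label{eq:dom}
\end{gather}
where $\psi$ ranges over the potentials that are $\rho$-small for $\cB^+$.
\end{lemma}

\begin{proof}
The set $S_j$ is a uniform sample with rate $2^{-j}/K$. Lemma~\ref{lem:count} and~\eqref{eq:ranks} bound the first expectation by $\sum_j2n_j2^jK\le4K^{-4}m$. For the second, apply Proposition~\ref{prop:domination} to the potentials on $G_j$ modulo constants, with $M=L_{B_j}$ and $v_e=\sqrt{w_e}\,b_e$. Then sum over $j$, using $3\sum_j4^{-j}2^{j/2}<5$.
\end{proof}

\subsection{Integration along a Chain}

A recursive call returns a field, but we need a potential. We obtain one by integrating along the forests and removing the circulation at each level before it can be amplified.

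Let $Q_j$ be the orthogonal projector onto the circulations of the network $B_j$. Each field $f$ on $B_j$ has the form $f=\nabla\phi+Q_jf$, and we call $\phi$ its \emph{least-squares potential}.

\begin{lemma}[Integration]\label{lem:integrate}
Fix a chain $\cB$ and a field $f_j$ on each $B_j$. Let $\gamma_j$ be the least-squares potential of $f_j$, and put $\sigma=\sum_j\norm{Q_jf_j}_{B_j}$. Using $O(\sum_j\abs{B_j})$ operations and one call on each $B_j$, which takes $O(j+\log K)$ steps, we can compute a potential
$$
x=\sum\nolimits_j\gamma_j+\psi
$$
with the following properties.
\begin{enumerate}
\item With probability at least $1-K^{-3}$, the error $\psi$ is $K^{-3}\sigma$-small for $\cB$.
\item In every case, $\nabla\psi$ is a function of the fields $Q_jf_j$ and the random choices made inside the calls.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $h_0=0$. For $j=0,\dots,J-1$, proceed as follows.
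\begin{enumerate}
\item[(a)] Put $y_j=f_j+h_j$. Subtract from $y_j$ the gradient that agrees with it on $\cT_j$, and call the result $y_j'$. Make a call on $(B_j,y_j',0)$ with accuracy $\eps_j=K^{-3}4^{-j}/(24k_j)$. Let $c_j$ be the output.
\item[(b)] Integrate $y_j-c_j$ along $F_j$ to obtain $x_j$.
\item[(c)] Let $h_{j+1}$ be the restriction of $y_j-c_j-\nabla x_j$ to $B_{j+1}$.
\end{enumerate}
Return $x=\sum_jx_j$. The sum can be accumulated from the coarsest level in linear time.

We claim that $h_j=\nabla\xi_j+s_j$ for a potential $\xi_j$ on $G_j$ and an error field $s_j$, defined recursively from $\xi_0=0$ and $s_0=0$. Let $\omega_j$ be the least-squares potential of $s_j$. Then
$$
y_j-c_j=\nabla\phi_j+r_j,\quad\text{where}\quad
\phi_j=\gamma_j+\xi_j+\omega_j\quad\text{and}\quad r_j=Q_jy_j-c_j.
$$
Let $\xi_{j+1}$ be the potential on $G_{j+1}$ that agrees with $\phi_j$ at the terminals. The potential $\chi_j=\phi_j-\xi_{j+1}-x_j$ vanishes at the terminals, and $\nabla\chi_j=-r_j$ on $F_j$. The claim persists with $s_{j+1}=\nabla\chi_j+r_j$, restricted to $B_{j+1}$.

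Sum the identities $x_j=\gamma_j+\xi_j-\xi_{j+1}+\omega_j-\chi_j$. Since $\xi_J$ is constant, we find that $\psi=\sum_j(\omega_j-\chi_j)$ up to a constant.

The input $y_j'$ depends on $y_j$ only through $Q_jy_j=Q_j(f_j+s_j)$. Moreover, $r_j$ determines $\chi_j$ and $s_{j+1}$. Property (2) follows by induction.

All the calls succeed with probability at least $1-\sum_j\eps_j\ge1-K^{-3}$. In that event, $\norm{r_j}_{B_j}\le\eps_j\norm{Q_jy_j}_{B_j}$. By~\eqref{eq:poincare}, both $\norm{\nabla\chi_j}$ and $\norm{s_{j+1}}_{B_{j+1}}$ are at most
$$
3k_j\norm{r_j}_{B_j}\le\tfrac18K^{-3}4^{-j}\norm{Q_jy_j}_{B_j}.
$$
Induction now gives $\norm{Q_jy_j}_{B_j}\le\sum_{i\le j}\norm{Q_if_i}_{B_i}\le\sigma$. Since $\norm{\nabla\omega_j}_{B_j}\le\norm{s_j}_{B_j}$, we conclude that
$$
\norm{\nabla(\omega_j-\chi_j)}_{B_j}\le(\tfrac12+\tfrac18)K^{-3}4^{-j}\sigma.
$$
This is property (1).
\end{proof}

\subsection{Finding the Important Edges}

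Sprinkle the chain $(\cT_j)$ to obtain a chain $\cA$, and sprinkle again to obtain $\cB=\cA^+$. A \emph{probe} is the output of Lemma~\ref{lem:integrate} on $\cB$ when the fields $f_j$ have independent centered normal entries, with variance $1/w_e$ on the edge $e$. Draw three probes $x^1,x^2,x^3$, independently given $\cB$, and define
$$
p_e:=\min\Big\{1,\ K^{-1}+K^3\sum\nolimits_{i=1}^3w_e(\nabla_ex^i)^2\Big\}.
$$

\begin{lemma}[Probes]\label{lem:probe}
For each edge $e$,
\begin{equation}\label{eq:tail}
\Expect\big[\tau_e(\cB)\,\ind\{p_e<1\}/p_e\big]\le K^{-3}.
\end{equation}
Furthermore, $\sum_ep_e\le Cm/K$ with probability at least $0.99$.
\end{lemma}

\begin{proof}
Condition on $\cB$, and write a probe as $x=\gamma+\psi$, where $\gamma=\sum_j\gamma_j$. The potential $\gamma_j=L_{B_j}^\dagger\dv f_j$ is Gaussian with covariance $L_{B_j}^\dagger$, and it is independent of $Q_jf_j$. Therefore, $\sqrt{w_e}\,\nabla_e\gamma$ is centered normal with variance $\tau_e(\cB)$. By Lemma~\ref{lem:integrate}(2), it is independent of $\nabla\psi$, \emph{whether or not the calls succeed}.

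Suppose that $\tau_e(\cB)>0$, since otherwise~\eqref{eq:tail} needs no proof. Given the three errors,
$$
\sum\nolimits_iw_e(\nabla_ex^i)^2=\tau_e(\cB)\,\abs{\zeta+\mu}^2,
$$
where $\zeta$ is standard normal in $\R^3$ and $\mu$ is fixed. Among balls of a given radius, the centered ball has the largest Gaussian measure~\cite{And55}. Thus $\Expect\abs{\zeta+\mu}^{-2}\le\Expect\abs{\zeta}^{-2}=1$. This proves~\eqref{eq:tail}.

For the second claim, consider a single probe. The quantity $\min\{1,K^3w_e(\nabla_ex)^2\}$ is at most
$$
2K^3\min\{1,w_e(\nabla_e\gamma)^2\}+\ind\{\tau_e(\cA)>1\}
+2K^{3/2}\,\ind\{\tau_e(\cA)\le1\}\sqrt{w_e}\,\abs{\nabla_e\psi}.
$$
By Jensen's inequality and~\eqref{eq:few}, the first two terms have a sum over $e$ whose expectation is at most $Cm/K$.

Next, $\Expect\sigma\le\sum_j(\Expect\abs{B_j})^{1/2}\le C\sqrt m$. So, outside an event of probability $10^{-3}$, the error $\psi$ is $CK^{-3}\sqrt m$-small for $\cA^+$. Apply~\eqref{eq:dom} conditionally on $\cA$, with $a_e=\ind\{\tau_e(\cA)\le1\}$. Off the exceptional event, the third term contributes at most
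$$
C\cdot K^{3/2}\cdot K^{-3}\sqrt m\cdot\sqrt K\cdot\sqrt m=Cm/K
$$
in expectation. Add up the three probes, and invoke Markov's inequality.
\end{proof}

Now sprinkle once more to obtain $\cB^+$. Put $q_e=1$ for $e\in B_0^+$ and $q_e=p_e$ otherwise. Form a network $\tilde G$ by keeping each edge independently with probability $q_e$ and giving it the weight $\tilde w_e=w_e/q_e$. Set $\tilde w_e=0$ for the discarded edges. A tilde marks the operators of $\tilde G$, and $\norm{\cdot}_{\tilde G}$ is its norm on fields.

\begin{lemma}[Sample]\label{lem:sample}
We have $\tilde w_e\le Kw_e$. For every fixed field $f$ on $G$,
$$
\Expect\norm f_{\tilde G}^2=\norm f^2
\quad\text{and}\quad
\Expect\norm{\dv f-\widetilde{\dv}f}_{\tilde L^\dagger}^2\le K^{-3}\norm f^2.
$$
\end{lemma}

\begin{proof}
Only the last claim requires an argument. Since $\tilde L\psdge L_{B_0}$, we may replace $\tilde L^\dagger$ by $L_{B_0}^\dagger$. Given the chains and the probes, the vector $\sum_e(w_e-\tilde w_e)f_eb_e$ is a sum of independent centered terms. Its expected squared norm is
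$$
\sum\nolimits_ew_ef_e^2\,\tau_e(B_0)\,(1-q_e)/q_e.
$$
Take the expectation, and use~\eqref{eq:tail}.
\end{proof}

\subsection{Estimating the Target}

Let $(G,y,g)$ be an instance, and write its target as $z_\star=y+\nabla\phi_\star$. Construct $\cB$, $\cB^+$, and $\tilde G$ as above. Make a call on $(\tilde G,y,g)$ with accuracy $K^{-3}$, and let $\tilde z$ be the output. Apply Lemma~\ref{lem:integrate} to the chain $\cB^+$, with $f_0=\tilde z-y$ on $B_0^+$ and with $f_j=0$ for $j\ge1$. Let $x$ be the resulting potential. Our estimate is
$$
u_e:=\begin{cases}\tilde z_e,&p_e=1,\\ y_e+\nabla_ex,&p_e<1.\end{cases}
$$

\begin{lemma}[Estimate]\label{lem:estimate}
There is an event $\cE$ with probability at least $0.99$ such that, for all fixed $a_e\ge0$,
$$
\Expect\Big[\ind_\cE\sum\nolimits_ea_e\sqrt{w_e}\,\abs{(u-z_\star)_e}\Big]
\le CK^{-1}\norm{z_\star}\Big(\sum\nolimits_ea_e^2\Big)^{1/2}.
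$$
\end{lemma}

\begin{proof}
The target of the instance on $\tilde G$ has the form $z_\star+\nabla\omega$, where $\tilde L\omega=\dv z_\star-\widetilde{\dv}z_\star$. By Lemma~\ref{lem:sample} and Markov's inequality, with probability at least $0.995$,
$$
\norm{\tilde z-z_\star}_{\tilde G}
\le\norm{\nabla\omega}_{\tilde G}+K^{-3}\norm{z_\star+\nabla\omega}_{\tilde G}
\le\rho:=CK^{-3/2}\norm{z_\star}.
$$
Let $\cE$ be the event that this bound holds and that the conclusion of Lemma~\ref{lem:integrate}(1) holds.

On $\cE$, the edges with $p_e=1$ contribute at most $\rho(\sum_ea_e^2)^{1/2}$ by Cauchy--Schwarz. We also have $\norm{f_0-\nabla\phi_\star}_{B_0^+}\le\rho$. It follows that $\sigma\le\rho$ and $\norm{\nabla(\gamma_0-\phi_\star)}_{B_0^+}\le\rho$, so $x-\phi_\star$ is $2\rho$-small for $\cB^+$.

The last sprinkling is independent of $\cB$ and the probes. Condition on these, and apply~\eqref{eq:dom} with the coefficients $a_e\ind\{p_e<1\}$. The edges with $p_e<1$ contribute at most
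$$
10\rho\sqrt K\,\Expect\Big(\sum\nolimits_ea_e^2\,\ind\{p_e<1\}\big(1+\tau_e(\cB)\big)\Big)^{1/2}
\le20\rho\sqrt K\,\Big(\sum\nolimits_ea_e^2\Big)^{1/2}.
$$
The last inequality follows from Jensen's inequality and~\eqref{eq:tail}.
\end{proof}

\subsection{Demonstration of Proposition~\ref{prop:edges}}

Compute three independent copies of the estimate $u$, each with its own chains and probes. Let $\hat u$ be their edgewise median, and put $f=z_\star-\hat u$. Lemmas~\ref{lem:median} and~\ref{lem:estimate} show that
$$
\norm f\le CK^{-1}\norm{z_\star}\quad\text{with probability at least $0.95$.}
$$

It remains to restore feasibility. We know the demand $\dv f=g-\dv\hat u$. Construct a fourth independent sample $\tilde G$, and make a call on $(\tilde G,0,\dv f)$ with accuracy $K^{-3}$. The target of this call has norm
$$
\norm{\dv f}_{\tilde L^\dagger}\le\norm f_{\tilde G}+\norm{\dv f-\widetilde{\dv}f}_{\tilde L^\dagger}.
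$$
Since $f$ is independent of the new sample, Lemma~\ref{lem:sample} shows that the output $t$ satisfies $\norm t_{\tilde G}\le C\norm f$ with probability at least $0.99$.

Transfer the currents to $G$ by setting $t_e'=\tilde w_et_e/w_e$ on the sampled edges and $t_e'=0$ elsewhere. Then $\dv t'=\dv f$ and $\norm{t'}\le\sqrt K\,\norm t_{\tilde G}$. The field $z=\hat u+t'$ is always feasible. With probability at least $0.9$,
$$
\norm{z-z_\star}\le\norm f+\norm{t'}\le CK^{-1/2}\norm{z_\star}\le\tfrac12\norm{z_\star}.
$$

Finally, we impose the size limits. Each chain results from at most three sprinklings, so its $j$th level has expected size at most $4\cdot2^{-j}m/K$. By Markov's inequality and a union bound over $j$, with probability at least $0.99$, every level of every chain has at most $C2^{-j/2}m/K$ edges. By Lemma~\ref{lem:probe} and Markov's inequality, with probability at least $0.9$, all four samples $\tilde G$ have at most $Cm/K$ edges.

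If one of these limits is exceeded, abandon the computation and return the feasible field supported on $\cT_0$. The success probability remains above $1/2$. There are fifteen integrations and four other calls, and the remaining work is $O_K(m)$. This completes the proof. \qed

\section{Removing Vertices}\label{sec:vertices}

This section demonstrates Proposition~\ref{prop:vertices}. Here a crude deterministic preconditioner is available, so a variance bound suffices to control the sample. Let $T$ and $F$ be given by Lemma~\ref{lem:forest} with parameter $k$. Write $\bar G=G/F$, and let $\bar L$ be its Laplacian. All calls in this section have accuracy $k^{-10}$.

\subsection{Local Computations}

Let $P$ be the orthogonal projector onto the gradients of potentials that vanish on $T$. On these potentials, \eqref{eq:poincare} gives $L_F\psdle L\psdle4k^2L_F$. We can therefore run Richardson iteration with the forest as preconditioner. Given only $\dv f$, it produces, with $O_k(m)$ operations, a potential $\chi$ that vanishes on $T$ and satisfies
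\begin{equation}\label{eq:local}
\norm{\nabla\chi-Pf}\le k^{-10}\norm f.
\end{equation}

We also need the dual of~\eqref{eq:poincare}. For any field $f$, there is a unique field $r$ supported on $F$ with $\dv r=\dv f$ off $T$, and
\begin{equation}\label{eq:dual}
\norm r\le2k\,\norm{Pf}.
\end{equation}
Indeed, integrate $r$ along $F$ to obtain $\chi$. Then $\norm r^2=\langle r,\nabla\chi\rangle=\langle f,\nabla\chi\rangle\le\norm{Pf}\cdot2k\norm r$.

\begin{lemma}[Crude Solution]\label{lem:crude}
Given an instance $(G,y,g)$, we can compute a field $\bar z$ and a feasible field $z$ using one call on $\bar G$ and $O(m)$ operations. If the call succeeds, then
$$
\norm{\bar z-z_\star}\le5k\norm{z_\star}
\quad\text{and}\quad
\norm{z-z_\star}\le15k^2\norm{z_\star}.
$$
In addition, $\bar z-z_\star$ is within distance $3k^{-9}\norm{z_\star}$ of a gradient.
\end{lemma}

\begin{proof}
After subtracting a gradient, we may assume that $y=0$ on $F$. Sum $g$ over each tree to form a demand $\bar g$. Let $\bar z$ be the output of a call on $(\bar G,y,\bar g)$, and let $\bar z_\star$ be the target of this call.

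Write $z_\star-y=\nabla\xi+\nabla\chi$, where $\xi$ is a potential on $\bar G$ and $\chi$ vanishes on $T$. On $F$, we have $\nabla\chi=z_\star$, so $\norm{\nabla\chi}\le2k\norm{z_\star}$. The field $\bar z_\star-z_\star$ is a circulation of $\bar G$ that differs from $-\nabla\chi$ by a gradient of $\bar G$. Hence $\norm{\bar z_\star-z_\star}\le2k\norm{z_\star}$.

On success, $\norm{\bar z-\bar z_\star}\le3k^{-9}\norm{z_\star}$. Since $\bar z_\star-z_\star$ is a gradient on $G$, the claims about $\bar z$ follow.

The demand $g-\dv\bar z$ always sums to zero on each tree, so it is the divergence of a field $r$ supported on $F$. Put $z=\bar z+r$, and apply~\eqref{eq:dual} with $f=z_\star-\bar z$.
\end{proof}

\subsection{Sampling the Schur Complement}

Let $\Sigma$ be the Schur complement of $L$ onto $T$. For a potential $\xi$ on $\bar G$, the field $(I-P)\nabla\xi$ is the gradient of the harmonic extension of the terminal values, and its norm is $\norm\xi_\Sigma$. Apply~\eqref{eq:poincare} to the difference between $\xi$ and its harmonic extension to see that
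\begin{equation}\label{eq:schur}
\Sigma\psdle\bar L\psdle9k^2\Sigma.
\end{equation}

We will sample $\Sigma$ by random walks. Very heavy edges can trap a walk, so we first cap the weights. For a nonterminal vertex $v$, let $\lambda_v$ be the least weight on the path in $F$ from $v$ to its terminal. Put $\lambda_v=\infty$ on $T$. For an edge $e$ with endpoints $v$ and $v'$, define
$$
w_e':=\min\{w_e,\ k^6\lambda_v,\ k^6\lambda_{v'}\}.
$$
Let $\Sigma'$ be the Schur complement for these weights.

\begin{lemma}[Capping]\label{lem:cap}
We have $(1-2k^{-4})\Sigma\psdle\Sigma'\psdle\Sigma$. From any vertex, the random walk with weights $w'$ reaches $T$ after $O_k(1)$ expected moves.
\end{lemma}

\begin{proof}
The upper bound holds because $w'\le w$. For the lower bound, take a demand supported on $T$, and let $i_e$ be the electrical currents for the weights $w$.

Suppose that $w_e'=k^6\lambda_v<w_e$ for an endpoint $v$ of $e$. Let $X$ be the set of vertices reachable from $v$ along edges with weight greater than $\lambda_v$. This set contains both endpoints of $e$. By Lemma~\ref{lem:forest}(1), it lies in one component of $F-T$. Its boundary $\partial X$ therefore has at most $k$ edges, each with weight at most $\lambda_v$.

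The electrical current is acyclic, so it decomposes into paths between terminals. Every path through $e$ crosses $\partial X$. Thus $\abs{i_e}\le\sum_{f\in\partial X}\abs{i_f}$, and
$$
\frac{i_e^2}{w_e'}\le k^{-5}\sum\nolimits_{f\in\partial X}\frac{i_f^2}{w_f}.
$$
A given edge $f$ appears on the right for at most $2k$ edges $e$. So the energy of the current for the weights $w'$ is at most $1+2k^{-4}$ times its energy for $w$. Since electrical flows minimize energy, $(\Sigma')^\dagger\psdle(1+2k^{-4})\Sigma^\dagger$.

At a nonterminal vertex $v$, the capped weights sum to at most $k^7\lambda_v$. The forest edge toward the terminal has capped weight at least $\lambda_v$. Hence the walk follows the forest to $T$, within $k$ moves, with probability at least $k^{-7k}$.
\end{proof}

Loops do not affect a Laplacian, and we ignore them in the next construction, which comes from~\cite{DGGP19}. For an edge $e$, run independent walks from its two endpoints until they reach $T$. Together with $e$, they form a walk $\pi$ between terminals. Let $b_\pi$ be the difference of the indicators of its ends, and let $R(\pi)$ be the sum of $1/w'$ along $\pi$, with multiplicity. Put $Y_e=b_\pi b_\pi^*/R(\pi)$. Then
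\begin{equation}\label{eq:walks}
\sum\nolimits_e\Expect Y_e=\Sigma'
\quad\text{and}\quad
Y_e(\Sigma')^\dagger Y_e\psdle Y_e.
\end{equation}

To check the first relation, let $\mu(\pi)$ be the product of the capped weights along $\pi$, divided by the product of the weighted degrees of its interior vertices. The Neumann series for the Schur complement gives $\Sigma'=\sum_\pi\mu(\pi)b_\pi b_\pi^*$, where a walk is identified with its reversal. A particular traversal of $e$ in $\pi$ generates $\pi$ with probability $\mu(\pi)/w_e'$. These probabilities sum to $\mu(\pi)R(\pi)$. The second relation holds because the effective resistance between the ends of $\pi$ is at most $R(\pi)$.

Let $\tilde\Sigma$ be the average of $k^{20}$ independent copies of $\sum_eY_e$, and define
$$
\tilde L:=\tilde\Sigma+k^{-6}\bar L.
$$
This is the Laplacian of a network $\tilde G$ on $T$ with at most $2k^{20}m$ edges, which contains a scaled copy of $\bar G$. It takes $O_k(m)$ expected operations to construct.

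\begin{lemma}\label{lem:schur}
Fix a demand $d$ on $T$. With probability at least $0.99$,
$$
\norm{\tilde L^\dagger d-\Sigma^\dagger d}_\Sigma\le Ck^{-4}\norm d_{\Sigma^\dagger}.
$$
\end{lemma}

\begin{proof}
By~\eqref{eq:schur} and Lemma~\ref{lem:cap}, the matrix $\Expect\tilde L$ lies between $(1-2k^{-4})\Sigma$ and $(1+9k^{-4})\Sigma$. So $\xi'=(\Expect\tilde L)^\dagger d$ satisfies $\norm{\xi'-\Sigma^\dagger d}_\Sigma\le Ck^{-4}\norm d_{\Sigma^\dagger}$.

Next, $\tilde L^\dagger d-\xi'=\tilde L^\dagger(\Sigma'-\tilde\Sigma)\xi'$ up to a constant, and $\tilde L\psdge k^{-6}\Sigma$ always. Independence and~\eqref{eq:walks} yield
$$
\Expect\norm{\tilde L^\dagger d-\xi'}_\Sigma^2
\le k^{12}\,\Expect\norm{(\Sigma'-\tilde\Sigma)\xi'}_{(\Sigma')^\dagger}^2
\le k^{-8}\norm{\xi'}_{\Sigma'}^2.
$$
Apply Markov's inequality.
\end{proof}

\subsection{Demonstration of Proposition~\ref{prop:vertices}}

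The step makes three calls. We describe it on the event that they all succeed and that the conclusion of Lemma~\ref{lem:schur} holds. For large $k$, this event has probability greater than $1/2$.

Compute $\bar z$ by Lemma~\ref{lem:crude}, and put $f=z_\star-\bar z$. We know the demand $\dv f=g-\dv\bar z$. The lemma gives
\begin{equation}\label{eq:f}
\norm f\le5k\norm{z_\star}
\quad\text{and}\quad
\norm{f-\nabla L^\dagger\dv f}\le3k^{-9}\norm{z_\star}.
\end{equation}
Our goal is to approximate $\nabla L^\dagger\dv f$.

First, we move the demand to the terminals. Use~\eqref{eq:local} to find $\chi_1$ with $\norm{\nabla\chi_1-Pf}\le k^{-10}\norm f$. Put $f_1=f-\nabla\chi_1$. Sum $\dv f_1$ over each tree to obtain a demand $d$ on $T$. Then $d=\dv(f_1-r)$, where $r$ is the forest field associated with $f_1$ in~\eqref{eq:dual}. Since $\norm r\le2k^{-9}\norm f$,
\begin{equation}\label{eq:move}
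\norm{\nabla L^\dagger\dv f-\nabla\chi_1-\nabla L^\dagger d}\le2k^{-9}\norm f
\quad\text{and}\quad
\norm d_{\Sigma^\dagger}=\norm d_{L^\dagger}\le3\norm f.
\end{equation}

Second, we solve on the terminals. Construct $\tilde G$, and make a call on $(\tilde G,0,d)$. Let $h$ be the restriction of the output to the copy of $\bar G$, regarded as a field on $G$. Write $\tilde\xi=\tilde L^\dagger d$. The copy has weights $k^{-6}w_e$, and $\norm d_{\tilde L^\dagger}\le k^3\norm d_{\Sigma^\dagger}$. Therefore,
$$
\norm{h-\nabla\tilde\xi}\le k^3\cdot k^{-10}\cdot k^3\norm d_{\Sigma^\dagger}\le3k^{-4}\norm f.
$$
By~\eqref{eq:schur} and Lemma~\ref{lem:schur}, we also have $\norm h\le Ck\norm f$.

Third, we extend harmonically. Use~\eqref{eq:local} to find $\chi_2$ with $\norm{\nabla\chi_2-Ph}\le k^{-10}\norm h$. Since $\nabla L^\dagger d=(I-P)\nabla\Sigma^\dagger d$,
\begin{equation}\label{eq:extend}
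\norm{h-\nabla\chi_2-\nabla L^\dagger d}
\le k^{-10}\norm h+\norm{h-\nabla\tilde\xi}+\norm{\tilde\xi-\Sigma^\dagger d}_\Sigma
\le Ck^{-4}\norm f.
\end{equation}

Combine~\eqref{eq:f}, \eqref{eq:move}, and~\eqref{eq:extend}. The field $u=\bar z+\nabla\chi_1+h-\nabla\chi_2$ satisfies
$$
\norm{u-z_\star}\le Ck^{-3}\norm{z_\star}.
$$
To finish, apply Lemma~\ref{lem:crude} to the instance $(G,y-u,g-\dv u)$, and add the feasible output to $u$. The result is always feasible for the original instance. Its error is at most $15k^2\cdot Ck^{-3}\norm{z_\star}\le\frac12\norm{z_\star}$. \qed

\section{From Flows to Potentials}

We conclude with the proof of Theorem~\ref{thm:potentials}. We may assume that $m$ is large. Put $\phi_\star=L^\dagger g$. Theorem~\ref{thm:main}, applied with a tolerance $\eps'$, gives a field
$$
z=\nabla\phi_\star+r\quad\text{with}\quad\norm r\le\eps'\norm{\nabla\phi_\star}.
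$$

With $k=2m$, Lemma~\ref{lem:forest} produces a single terminal. Hence integration along a maximum spanning tree amplifies the error by a factor of at most $4m$. The choice $\eps'=\eps/(4m)$ proves the claim for arbitrary weights.

For polynomially bounded weights, we reduce the amplification to a power of $\ell=\lceil\log_2m\rceil$. This is where the matrix Freedman inequality is useful: after a contraction, we can afford its dimensional factor. Apply Lemma~\ref{lem:forest} with $k=\ell^2$, and let $\bar G=G/F$. The next construction follows the pattern of~\cite{KMP11}, with a spanner~\cite{Awe85} in place of a low-stretch tree.

\begin{lemma}\label{lem:subgraph}
With $O(m\log\log m)$ operations, we can find a spanning subnetwork $H$ of $\bar G$, of expected size $O(m/\ell)$, such that $\bar L\psdle O(\ell^3)\cdot L_H$ with probability at least $0.99$.
\end{lemma}

\begin{proof}
Use binary search to divide the edges into $O(\ell)$ classes, within which the weights differ by at most a factor of two. Treat each class as an unweighted graph on $T$. Grow a breadth-first ball from a remaining vertex until the next layer fails to more than double the number of vertices. Keep a breadth-first tree of the enlarged ball, delete the inner ball, and repeat.

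This takes linear time and keeps at most $2\abs T$ edges per class. The endpoints of each edge are joined by $O(\ell)$ kept edges from the same class. So the set $H_0$ of all kept edges has size $O(m/\ell)$, and $\tau_e(H_0)\le C\ell$ for every edge $e$.

Let $S$ be a uniform sample with rate $1/\ell$, with indicators $\delta_e$, and put $H=H_0\cup S$. Set $N=\bar L+A\ell^3L_{H_0}$ for a large constant $A$. Working modulo constants, define $v_e=\sqrt{w_e}\,N^{-1/2}b_e$, so that $\abs{v_e}^2\le C/(A\ell^2)$ and $\sum_ev_ev_e^*\psdle I$.

Apply Theorem~\ref{thm:freedman} to $X_e=(1-\ell\delta_e)v_ev_e^*$, with $R=\sigma^2=C/(A\ell)$ and $t=1/2$. With probability at least $0.99$, we obtain $\bar L-\ell L_S\psdle\frac12N$. Rearrange to get $\bar L\psdle2\ell L_S+A\ell^3L_{H_0}$.
\end{proof}

Integrate $z$ along $F$ to obtain $x_1$. Write $\phi_\star=x_1+\xi+\chi$, where $\xi$ is a potential on $\bar G$ and $\chi$ vanishes on $T$. Since $\nabla\chi=-r$ on $F$, inequality~\eqref{eq:poincare} gives $\norm{\nabla\chi}\le2k\norm r$. The field $y=z-\nabla x_1$ equals $\nabla\xi+s$, where $\norm s\le3k\norm r$.

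Make a call on $(H,y,0)$ with accuracy $1/m$, and let $c$ be the output. Its expected cost is $O((m/\ell)\log m)=O(m)$. Integrate $y-c$ along a maximum spanning tree of $H$ to obtain a potential $\xi'$.

The least-squares potential of $y$ on $H$ differs from $\xi$ by at most $\norm s$ in the energy norm of $H$. If the call succeeds, its error is at most $\norm s/m$, and integration multiplies this by at most $4m$. Thus $\norm{\nabla(\xi'-\xi)}_H\le5\norm s$. By Lemma~\ref{lem:subgraph}, the potential $x=x_1+\xi'$ satisfies
$$
\norm{x-\phi_\star}_L\le\norm{\nabla\chi}+\norm{\nabla(\xi'-\xi)}\le O(\ell^{7/2})\cdot\norm r.
$$
Choose $\eps'=\eps/\ell^4$. For large $m$, the error is at most $\eps\norm{\phi_\star}_L$ with probability at least $3/4$. The expected cost is $O(m\log(1/\eps)+m\log\log m)$. \qed

\end{document}
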